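# A spectral criterion for complete rationality, and non-degeneracy of the braiding for every conformal net

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conformal net of central charge $c$ is either completely rational, or has irreducible sectors whose conformal weights decrease strictly to a limit in $[0,c/24]$. In particular, the Kawahigashi–Longo–Müger theorem applies to every conformal net with finitely many irreducible sectors, or merely finitely many twists. Nothing is assumed about statistical dimensions or conjugates. We also prove that two conclusions of that theorem need no finiteness hypothesis at all: for every conformal net, the two-interval inclusion is generated by a charge transporter, and the braiding is non-degenerate.

## 1. Introduction

A *conformal net* $\mathcal A$ is an irreducible, local, diffeomorphism covariant net of von Neumann algebras on $S^1$. Representations are locally normal and act on separable Hilbert spaces. For $E\subset S^1$, let $E'$ be the interior of the complement. If $E$ is a union of two intervals with disjoint closures, put
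$$\hat{\mathcal A}(E)=\mathcal A(E')',\qquad \mu_{\mathcal A}=[\hat{\mathcal A}(E):\mathcal A(E)].$$
The net is *completely rational* if it is split and strongly additive and $\mu_{\mathcal A}<\infty$.

### Previous results

Kawahigashi, Longo and Müger [KLM] proved the following for completely rational nets.

* **(K1)** There are finitely many irreducible sectors $\rho_i$. They all have finite dimension, and $\mu_{\mathcal A}=\sum_i d(\rho_i)^2$.
* **(K2)** $\mathcal A(E)\subset\hat{\mathcal A}(E)$ is the Longo–Rehren inclusion of these sectors. In particular, $\hat{\mathcal A}(E)$ is generated by $\mathcal A(E)$ and charge transporters.
* **(K3)** The braiding is non-degenerate, so the sectors form a modular tensor category.

For conformal nets the hypotheses were later weakened. Morinelli, Tanimoto and Weiner [MTW] showed that the split property is automatic. Longo and Xu [LX, Theorem 5.3] showed that a split conformal net with $\mu_{\mathcal A}<\infty$ is strongly additive.

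The best criterion in terms of sectors is the dichotomy of [LX]: if there are at most countably many irreducible sectors *and all of them have finite dimension*, then $\mathcal A$ is completely rational. Finiteness of the dimensions is the hard hypothesis to check. For example, the recent proof that unitary strongly rational vertex operator algebras give completely rational nets [O] obtains it from a comparison of tensor categories, and then applies [LX].

For non-rational nets, the balanced tensor category of representations has recently been studied in general and computed for the Heisenberg net [MS1, MS2]. To my knowledge, non-degeneracy of its braiding was not known in general.

### New results

The *conformal weight* $h(\pi)\ge0$ of an irreducible representation $\pi$ is the lowest eigenvalue of its conformal Hamiltonian. It is defined whether or not $\pi$ has finite dimension.

**Theorem A.** *Let $\mathcal A$ be a conformal net of central charge $c$. Exactly one of the following holds.*

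1. *$\mathcal A$ is completely rational.*
2. *There are irreducible representations $\rho_n$ with $h(\rho_1)>h(\rho_2)>\cdots$ and $\lim_n h(\rho_n)\le c/24$.*

**Corollary B.** *For a conformal net the following are equivalent, and each implies (K1)–(K3).*

1. *$\mathcal A$ is completely rational.*
2. *$\mathcal A$ has finitely many irreducible sectors, a priori of arbitrary dimension.*
3. *The twists $e^{2\pi i h(\pi)}$ of the irreducible sectors take finitely many values.*
4. *For some $\epsilon>0$, only finitely many numbers in $[0,c/24+\epsilon]$ are conformal weights of irreducible sectors.*

**Theorem C.** *Every conformal net has a representation $\varpi$ with the following properties.*

1. *For every two-interval set $E$, the algebra $\hat{\mathcal A}(E)$ is generated by $\mathcal A(E)$ and one unitary transporting $\varpi$ from one component of $E$ to the other.*
2. *A representation having trivial monodromy with $\varpi$ is a direct sum of copies of the vacuum representation.*

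*In particular, the braided category of all representations has trivial Müger center.*

Theorem C assumes neither strong additivity nor any finiteness. Like [LX] and [MTW], but unlike [KLM], we use diffeomorphism covariance. We do not decide whether countably many sectors of arbitrary dimension force complete rationality.

### Method and credits

The standard Hilbert space of $\hat{\mathcal A}(E)$ carries two commuting representations of $\mathcal A$, one for each boundary circle of an annulus. We show that the heat semigroup of each is completely positive for the natural cone. If it has a ground state, a Perron–Frobenius argument produces conditional expectations, which force $\mu_{\mathcal A}<\infty$. A variational estimate puts the bottom of the spectrum in $[0,c/24]$.

The annular Hilbert space appears in [BDH] for strongly additive nets and in [G2] in general. We give a direct construction, with a gluing argument modelled on [BDH]. Perron–Frobenius theory and the Beurling–Deny inequality on noncommutative $L^2$-spaces go back to [Gr] and [Ci]. The link between $e^{-sL_0}$ and modular operators comes from [BDL]. The use of dilations to pass from local to global statements follows [GL].

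## 2. Conventions and quoted results

We exclude the net $\mathcal A(I)=\mathbb C$, for which everything is trivial. Let $H$, $\Omega$ and $U$ be the vacuum Hilbert space, the vacuum vector and the projective representation of $\mathrm{Diff}_+(S^1)$. Put $\alpha_g=\operatorname{Ad}U(g)$. Intervals are open, non-empty and non-dense. Let $S$ be the upper half circle, $r(z)=\bar z$, and $\delta_t$ the group of Möbius dilations of $S$.

**(N1) Basic structure** (see [CKLW, Chapter 3]). The algebras $\mathcal A(I)$ are type III factors, and $\mathcal A(I)'=\mathcal A(I')$. They are additive: if an interval $I$ is a union of intervals $I_i$, then $\mathcal A(I)=\bigvee\mathcal A(I_i)$. If $g$ is supported in $I$, then $U(g)\in\mathcal A(I)$. For any $g$, the restriction of $\alpha_g$ to $\mathcal A(I)$ depends only on $g|_I$. The modular group of $(\mathcal A(S),\Omega)$ is given by the dilations, and the modular conjugation $J_0$ implements $r$.

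**(N2) Split property** [MTW]. If $I_1,I_2$ have disjoint closures, then $xy\mapsto x\otimes y$ extends to an isomorphism $\mathcal A(I_1)\vee\mathcal A(I_2)\cong\mathcal A(I_1)\bar\otimes\mathcal A(I_2)$. Consequently $H$ is separable.

**(N3) Stress-energy tensor.** For real $f\in C^\infty(S^1)$, let $T(f)=\sum\hat f_nL_n$. It is essentially self-adjoint on the space $H^{\rm fin}$ of finite energy vectors, and we use the same symbol for its closure. The unitary $e^{itT(f)}$ represents the flow $\operatorname{Exp}(tf)$ of $f\,\partial_\theta$, and $T(1)=L_0$.

By uniqueness of the diffeomorphism symmetry [CKLW, Theorem 6.10], $J_0U(g)J_0=U(rgr)$ projectively. Since $T(f)$ has vacuum expectation zero, this gives $J_0T(f)J_0=T(f\circ r)$.

If $f\ge0$ is supported in an interval, the sharp energy inequality of Fewster and Hollands [FH, Theorem 4.1] says that
$$m(f):=\inf\operatorname{spec}T(f)=\frac{c}{48\pi}\int_{\{f>0\}}\Big(f-\frac{f'^2}{f}\Big)\,d\theta>-\infty. \tag{2.1}$$
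This is their bound $-\frac{c}{12\pi}\int(\frac{d}{dv}\sqrt G)^2dv$, with $v=\tan(\theta/2)$ and $G=f\,dv/d\theta$.

**(N4) Covariance of representations** ([DFK], [He], [G1, Theorem 2.2]). Let $\mathcal G$ be the group of pairs $(g,V)$, where $g$ lies in the universal cover of $\mathrm{Diff}_+(S^1)$ and $V$ is a unitary representing $U(g)$. It carries the product of the $C^\infty$ and strong topologies.

Every representation $\pi$ has a strongly continuous unitary representation $U_\pi$ of $\mathcal G$ such that $U_\pi(g,V)=\pi_I(V)$ whenever $g$ is the canonical lift of a diffeomorphism supported in $I$. These elements generate $\mathcal G$. Thus $U_\pi$ takes values in $\pi(\mathcal A)''$, and
$$\operatorname{Ad}U_\pi(g,V)\circ\pi_I=\pi_{gI}\circ\alpha_g .$$

The universal cover of the Möbius group embeds in $\mathcal G$ by requiring $V\Omega=\Omega$. The generator $L_\pi$ of rotations is positive [We]. If $\pi$ is irreducible, then $e^{2\pi iL_\pi}$ is a scalar, so $h(\pi)=\inf\operatorname{spec}L_\pi$ is an eigenvalue.

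**(N5) Disintegration** [KLM, Appendix C]. Every representation of a split net on $S^1$ is a direct integral $\int^\oplus\pi_x$ of irreducible representations. Each rotation is a finite product of localized elements of $\mathcal G$, so $L_\pi=\int^\oplus L_{\pi_x}$.

**(N6) Mautner's lemma.** In a unitary representation of the universal cover of the Möbius group, an eigenvector $\eta$ of the group $\delta_t$ is invariant under the whole group.

Indeed, let $n$ lie in one of the two parabolic subgroups fixing an endpoint of $S$. Then $\langle n\eta,\eta\rangle=\langle\delta_tn\delta_{-t}\eta,\eta\rangle$ tends to $\|\eta\|^2$ as $t\to+\infty$ or as $t\to-\infty$. These two subgroups generate the group.

**(N7) Index.** A faithful normal conditional expectation $\mathcal E:M\to N$ between factors determines a faithful normal semifinite operator-valued weight $\mathcal E^{-1}$ from $N'$ to $M'$. The construction is natural under spatial isomorphisms, and $\operatorname{Ind}\mathcal E=\mathcal E^{-1}(1)$ [Ko].

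If there is a faithful normal conditional expectation from $N'$ onto $M'$, then *every* faithful normal semifinite operator-valued weight from $N'$ to $M'$ is semifinite on the relative commutant $N'\cap M$ [Ha, Theorem 6.6].

We also use standard modular theory, including Takesaki's theorem on conditional expectations [Ta].

## 3. A Perron–Frobenius theorem

Let $M$ act on a separable Hilbert space $\mathcal K$, with cyclic separating vector $\Omega_M$, modular conjugation $J$ and natural cone $\mathcal P$.

Call $\Theta\in B(\mathcal K)$ *completely positive* (c.p.) if, for every von Neumann algebra $R$ with a cyclic separating vector $\Omega_R$, the operator $\Theta\otimes1$ preserves the natural cone of $(M\bar\otimes R,\Omega_M\otimes\Omega_R)$. These cones do not change if $\Omega_M$ is replaced by another cyclic separating vector in $\mathcal P$. The following facts are immediate from the standard properties of natural cones.

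* Products, positive multiples and bounded strong limits of c.p. operators are c.p.
* The operators $yJyJ$ with $y\in M$ are c.p. So are the canonical unitary implementations of automorphisms of $M$.
* If $\Theta$ is c.p. for $M$, then $\Theta\otimes1$ is c.p. for $M\bar\otimes R$.
* A c.p. operator commutes with $J$.

Identify $\mathcal K$ with $L^2(M)$, so that $J\zeta=\zeta^*$ and $\mathcal P=L^2(M)_+$. Then $|\zeta^*|$ is the vector of $\mathcal P$ inducing the same functional on $M$ as $\zeta$. Let $s(\zeta)=s(|\zeta^*|)$ be the smallest projection $p\in M$ with $p\zeta=\zeta$. Two vectors of $\mathcal P$ are orthogonal exactly when their supports are orthogonal.

For $R=M_2(\mathbb C)$, the operator $\Theta\otimes1$ acts entrywise on $L^2(M\otimes R)=M_2(L^2(M))$. By polar decomposition,
$$Z_\pm(\zeta)=\begin{pmatrix}|\zeta^*|&\pm\zeta\\ \pm\zeta^*&|\zeta|\end{pmatrix}\ge0 .$$
If $\Theta$ is self-adjoint and c.p., expanding $\langle(\Theta\otimes1)Z_+,Z_-\rangle\ge0$ gives
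$$2\langle\Theta\zeta,\zeta\rangle\le\langle\Theta|\zeta^*|,|\zeta^*|\rangle+\langle\Theta|\zeta|,|\zeta|\rangle. \tag{3.1}$$

**Proposition 3.1.** *Let $\Theta\ge0$ be non-zero and c.p. Suppose that $\|\Theta\|$ is an eigenvalue, with eigenprojection $e$, and that $Q=M\cap\{\Theta\}'$ is a factor.*

*Then there is a faithful normal conditional expectation $\mathcal E:M\to Q$ with $exe=\mathcal E(x)e$ for all $x\in M$. Moreover, $Q$ acts standardly on $e\mathcal K$, with modular conjugation $J|_{e\mathcal K}$.*

*Proof.* Normalize $\|\Theta\|=1$. Then $e=\lim\Theta^n$ is c.p. By (3.1), if $\zeta\in e\mathcal K$ then $|\zeta^*|\in e\mathcal K$.

*Step 1: $s(\zeta)\in Q$ for every $\zeta\in e\mathcal K$.* We may assume $\zeta\in\mathcal P$. Put $p=s(\zeta)$ and let $\eta\in(1-p)\mathcal K$. Then
$$\langle\Theta|\eta^*|,\zeta\rangle=\langle|\eta^*|,\zeta\rangle=0,$$
so $p\,\Theta|\eta^*|=0$. The positive matrix $(\Theta\otimes1)Z_+(\eta)$ therefore has zero compression by $\operatorname{diag}(p,0)$, and hence is annihilated by this projection. Its upper right entry gives $p\,\Theta\eta=0$. So the self-adjoint operator $\Theta$ preserves $(1-p)\mathcal K$, and $p\in Q$.

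*Step 2: a cyclic separating eigenvector.* Let $(\zeta_n)$ be dense in the unit ball of $e\mathcal K\cap\mathcal P$, and let $\xi$ be the normalization of $\sum2^{-n}\zeta_n$. Then $s(\zeta)\le s(\xi)$ for every $\zeta\in e\mathcal K$.

Taking $\zeta=u\xi$ with $u\in Q$ unitary gives $us(\xi)u^*\le s(\xi)$. Thus $s(\xi)$ is central in $Q$, and so equals $1$. Since $\xi\in\mathcal P$, it is cyclic and separating for $M$. Let $\omega$ be its state and $\Delta$ its modular operator.

*Step 3: the expectation.* The map $\iota(x)=\Delta^{1/4}x\xi$ is an order isomorphism of $M_{sa}$ onto the set of $\eta=J\eta$ such that $-a\xi\le\eta\le a\xi$ for some $a>0$ [BR, Lemma 2.5.40]. Hence
$$\iota(\mathcal E(x))=e\,\iota(x)$$
defines a unital positive idempotent map $\mathcal E:M\to M$. It preserves $\omega=\langle\iota(\cdot),\xi\rangle$, so it is faithful and normal. The same order isomorphism for $M\otimes M_2(\mathbb C)$ shows that $\mathcal E$ is 2-positive.

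Let $Q_0$ be its range. For $x\in Q_0$, the element $\mathcal E(x^*x)-x^*x$ is positive by the Schwarz inequality and is annihilated by $\omega$. So $x^*x\in Q_0$. By polarization, $Q_0$ is a von Neumann subalgebra, and $\mathcal E$ is the $\omega$-preserving conditional expectation onto it.

By Takesaki's theorem, the projection $e_0$ onto $\overline{Q_0\xi}$ commutes with $\Delta^{it}$ and $J$, and $J$ restricts to the modular conjugation of $(Q_0,\xi)$. Also $e_0xe_0=\mathcal E(x)e_0$. Thus $e_0\iota(x)=\iota(\mathcal E(x))=e\,\iota(x)$, and so $e_0=e$.

*Step 4: $Q_0=Q$.* A projection $p\in Q_0$ equals $s(p\xi)$, so it lies in $Q$ by Step 1. Conversely, if $x\in Q$, then $x\xi=ex\xi=\mathcal E(x)\xi$, so $x\in Q_0$. ∎

## 4. The two annular representations

Put $I_1=S$, and cut $S'$ into three intervals so that $I_1,I_2,I_3,I_4$ are in counterclockwise order. From now on,
$$N=\mathcal A(I_1)\vee\mathcal A(I_3),\qquad M=(\mathcal A(I_2)\vee\mathcal A(I_4))'.$$
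These are factors by (N2), and $\mu_{\mathcal A}=[M:N]$.

Let $\gamma_1=\mathrm{id}$, let $\gamma_3$ be a Möbius map with $\gamma_3S=I_3$, and put $\beta_k=\alpha_{\gamma_k}$ for $k=1,3$. For $j=2,4$, choose $\phi_j\in\mathrm{Diff}_+(S^1)$ such that $\phi_j(I_j)=S'$ and such that $\phi_j=\gamma_k^{-1}$ near the common endpoint of $I_j$ and $I_k$, for both $k=1$ and $k=3$.

Choose intervals $\tilde I_2\supset\overline{I_2}$ and $\tilde I_4\supset\overline{I_4}$ with disjoint closures. Isomorphisms between type III factors on separable Hilbert spaces are spatial. So (N2) gives a unitary $W:H\to H\otimes H$ with
$$WxyW^*=\alpha_{\phi_2}(x)\otimes\alpha_{\phi_4}(y),\qquad x\in\mathcal A(\tilde I_2),\ y\in\mathcal A(\tilde I_4).$$
Then $WMW^*=\mathcal A(S)\bar\otimes\mathcal A(S)$. Hence $\Omega_M=W^*(\Omega\otimes\Omega)$ is cyclic and separating for $M$, with modular conjugation
$$J=W^*(J_0\otimes J_0)W.$$

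Choose small $r$-invariant intervals $O_\pm\ni\pm1$, and put $X=S\cup O_+\cup O_-$. We take them so small that $\gamma_1X$ and $\gamma_3X$ have disjoint closures, and that each $\gamma_kO_\pm$ lies in a part of $\tilde I_2$ or $\tilde I_4$ where $\phi_j=\gamma_k^{-1}$. Then, on each of the two algebras $\mathcal A(O_\pm)$,
$$\operatorname{Ad}W\circ\beta_k\quad\text{is either}\quad x\mapsto x\otimes1\quad\text{or}\quad x\mapsto1\otimes x. \tag{4.1}$$

Define
$$\beta_k^\sharp(x)=J\beta_k(J_0xJ_0)J,\qquad x\in\mathcal A(rX).$$
By (4.1), $\beta_k^\sharp=\beta_k$ on $\mathcal A(O_\pm)$. Moreover,
$$\beta_k(\mathcal A(S))=\mathcal A(I_k)\subset M,\qquad \beta_k^\sharp(\mathcal A(S'))=J\mathcal A(I_k)J\subset M'. \tag{4.2}$$

**Proposition 4.1.** *For $k=1,3$ there is a representation $\pi_k$ of $\mathcal A$ on $H$ with $\pi_{k,X}=\beta_k$ and $\pi_{k,rX}=\beta_k^\sharp$. The two representations commute, and*
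$$M\cap\pi_1(\mathcal A)'=\mathcal A(I_3),\qquad M\cap\pi_3(\mathcal A)'=\mathcal A(I_1).$$

*Proof. Existence.* Fix $k$. For an interval $K$ contained in $X$ or in $rX$, let $\pi_K$ be the restriction of $\beta_k$ or of $\beta_k^\sharp$ respectively. This is consistent, because $X\cap rX=O_+\cup O_-$.

Choose $\ell>0$ such that every interval of length at most $2\ell$ lies in one of $S,S',O_+,O_-$. Call an interval *short* if its length is at most $\ell$. Disjoint short intervals have commuting images. This is clear if both lie in $X$ or both lie in $rX$. Otherwise one lies in $S$ and the other in $S'$, and (4.2) applies.

Let $g$ be a diffeomorphism supported in a short interval $D$, and put $u=\pi_D(U(g))$. For every short $K$,
$$\operatorname{Ad}u\circ\pi_K=\pi_{gK}\circ\alpha_g. \tag{4.3}$$
If $K\cap D=\emptyset$, this is the commutation just proved. Otherwise $K\cup D$ is an interval of length at most $2\ell$ containing $gK$, and we compute in $\pi_{K\cup D}$.

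Call $I$ *good* if $\mathcal A(I)$ has a normal representation $\pi_I$ that restricts to $\pi_K$ for all short $K\subset I$. By additivity, $\pi_I$ is then unique, and it suffices to check the condition on a base of the topology of $I$. Short intervals are good. If $I$ is good and $g,u$ are as above, then $\operatorname{Ad}u\circ\pi_I\circ\alpha_g^{-1}$ shows, by (4.3), that $gI$ is good.

The diffeomorphisms supported in short intervals generate a group acting transitively on intervals. So every interval is good. By additivity, the $\pi_I$ are compatible with inclusions and take the prescribed values on $X$ and $rX$.

*Commutation.* The algebra $\pi_k(\mathcal A)''$ is generated by $\mathcal A(I_k)$, by $J\mathcal A(I_k)J$, and by the two $\operatorname{Ad}J$-invariant algebras $\mathcal A(\gamma_kO_\pm)$. The algebras $\mathcal A(\gamma_1X)$ and $\mathcal A(\gamma_3X)$ commute, and so do their conjugates by $J$. This covers every pair of generating algebras except $\mathcal A(I_k)$ and $J\mathcal A(I_l)J$ with $\{k,l\}=\{1,3\}$. Those commute by (4.2).

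*Relative commutants.* The commutation gives $\mathcal A(I_3)\subset M\cap\pi_1(\mathcal A)'$. Conversely, an element of $M\cap\pi_1(\mathcal A)'$ commutes with $\mathcal A(I_4)$, $\mathcal A(X)$ and $\mathcal A(I_2)$. These three intervals cover $I_3'$, so the element lies in $\mathcal A(I_3')'=\mathcal A(I_3)$. The other identity is proved in the same way. ∎

Write $U_k=U_{\pi_k}$ and $L^{(k)}=L_{\pi_k}$.

**Lemma 4.2.** *The unitaries $U_1(\delta_t)$ normalize $N$ and $M$.*

*Proof.* They normalize $\mathcal A(I_1)$ by covariance and commute with $\mathcal A(I_3)$. So they normalize $N$.

Write $\delta_t=gg'$, where $g$ is supported in $X$ and equals $\delta_t$ near $\overline S$. Then $g'$ is supported in $S'$. The factorization also holds in the universal cover, since all three lifts fix the points above $\pm1$. By (N4), $U_1(\delta_t)$ is a scalar multiple of $U(g)\,\beta_1^\sharp(U(g'))$. The second factor lies in $M'$. The first normalizes $M$, because $g$ preserves each of the four intervals $I_j$. ∎

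## 5. The annular Hamiltonian

**Lemma 5.1.** *Let $f\ge0$ be smooth and supported in an interval, with $f\circ r=f$. Then $e^{-sT(f)}$ is c.p. for $(\mathcal A(S),\Omega)$ for every $s\ge0$.*

*Proof.* The positive operators $P_\pm=T(1\pm\cos\theta)$ generate the parabolic subgroups fixing an endpoint of $S$. For $a\ge0$, the unitary $e^{\pm iaP_\pm}$ fixes $\Omega$ and conjugates $\mathcal A(S)$ into itself.

Fix $(R,\Omega_R)$. Put $\Xi=\Omega\otimes\Omega_R$, and let $\Delta$ be its modular operator for $\mathcal A(S)\bar\otimes R$. For a positive element $x$ of this algebra, $x_a=\operatorname{Ad}(e^{\pm iaP_\pm}\otimes1)(x)$ is again a positive element of it. The commutation relations between dilations and translations give
$$\Delta^{it}x_a\Xi=\big(\exp(\pm ie^{\mp2\pi t}aP_\pm)\otimes1\big)\,\Delta^{it}x\Xi,\qquad t\in\mathbb R.$$
Both sides extend continuously to the strip $-\frac12\le\operatorname{Im}t\le0$ and are holomorphic inside it. At $t=-i/4$ we get
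$$\Delta^{1/4}x_a\Xi=(e^{-aP_\pm}\otimes1)\,\Delta^{1/4}x\Xi .$$
The vectors $\Delta^{1/4}x\Xi$ with $x\ge0$ are dense in the natural cone, so $e^{-aP_\pm}$ is c.p. Since $P_++P_-=2L_0$ on $H^{\rm fin}$, Trotter's formula shows that $e^{-sL_0}$ is c.p.

For $\epsilon>0$, put
$$g(\theta)=\kappa\int_0^\theta\frac{d\theta'}{f(\theta')+\epsilon},$$
with $\kappa>0$ chosen so that $g(2\pi)=2\pi$. This diffeomorphism commutes with $r$, preserves $S$, and conjugates the flow of $f+\epsilon$ to rotation at speed $\kappa$. Hence
$$U(g)T(f+\epsilon)U(g)^*=\kappa L_0+\text{const}.$$

Let $v$ be the canonical implementation of $\alpha_g|_{\mathcal A(S)}$. Both $\operatorname{Ad}v$ and $\alpha_g$ commute with $\operatorname{Ad}J_0$. So $v^*U(g)$ commutes with $\mathcal A(S)$ and with $J_0\mathcal A(S)J_0$, and is a scalar. Therefore $e^{-sT(f+\epsilon)}$ is a positive multiple of $v^*e^{-s\kappa L_0}v$, and is c.p.

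Finally, $T(f+\epsilon)=T(f)+\epsilon L_0$ on the common core $H^{\rm fin}$. These operators are bounded below by $m(f)$, and converge to $T(f)$ in the strong resolvent sense as $\epsilon\to0$. So their semigroups converge boundedly and strongly. ∎

**Proposition 5.2.**

1. *For $k=1,3$ and $s\ge0$, the operator $e^{-sL^{(k)}}$ is c.p. for $(M,\Omega_M)$.*
2. *The number $h_*=\inf\operatorname{spec}L^{(1)}$ lies in $[0,c/24]$.*

*Proof.* Choose smooth $r$-invariant functions $0\le F_\pm\le1$, supported in $O_\pm$ and equal to $1$ near $\pm1$. Put $F=F_++F_-$. Let $f=1-F$ on $S$ and $f=0$ elsewhere. Then $f$ is smooth and supported in $S$, and
$$F+f+f\circ r=1 .$$

Put $B=\beta_k(T(F))$ and $Y=\beta_k(T(f))$. Both are bounded below by (2.1), and $Y$ is affiliated with $M$. Let $C$ be the self-adjoint sum of the strongly commuting operators $Y$ and $JYJ$. By construction and (N3), $\pi_k$ sends
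$$e^{itT(F)}\mapsto e^{itB},\qquad e^{itT(f)}\mapsto e^{itY},\qquad e^{itT(f\circ r)}\mapsto e^{itJYJ}.$$

*A product formula.* Trotter's formula for flows gives
$$\big(\operatorname{Exp}(\tfrac tnF)\operatorname{Exp}(\tfrac tnf)\operatorname{Exp}(\tfrac tnf\circ r)\big)^n\longrightarrow\text{rotation by }t$$
for the lifts to $\mathbb R$. The convergence is in $C^\infty$, as one sees by applying the same formula to the prolongations of the vector fields to jet spaces. Trotter's formula on $H$, with core $H^{\rm fin}$, gives
$$\big(e^{itT(F)/n}e^{itT(f)/n}e^{itT(f\circ r)/n}\big)^n\longrightarrow e^{itL_0}$$
strongly. Together these give convergence in $\mathcal G$. Applying $U_k$, we obtain
$$(e^{itB/n}e^{itC/n})^n\longrightarrow e^{itL^{(k)}}\quad\text{strongly, for every }t\in\mathbb R.$$

Temporarily add positive constants to $B$ and $C$ to make them positive, and add their sum to $L^{(k)}$. Both sides then extend to strongly continuous, contraction-valued functions on $\operatorname{Im}t\ge0$ that are holomorphic in the interior. Such functions are the Poisson integrals of their boundary values. Dominated convergence at $t=is$, followed by removal of the constants, gives
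$$e^{-sL^{(k)}}=\lim_n\,(e^{-sB/n}e^{-sC/n})^n . \tag{5.1}$$

*Proof of 1.* We have $e^{-sC}=yJyJ$ with $y=e^{-sY}\in M$, so $e^{-sC}$ is c.p. Also
$$e^{-sB}=\beta_k(e^{-sT(F_+)})\,\beta_k(e^{-sT(F_-)})$$
is c.p. by Lemma 5.1 and (4.1). Now apply (5.1).

*Proof of 2.* Take $k=1$, so that $B=T(F)$ and $Y=T(f)$. For a self-adjoint operator $D$ bounded below, write $D[\zeta]\in(-\infty,\infty]$ for its quadratic form. By Kato's product formula [Ka], the right side of (5.1) is the semigroup of the form sum of $B$ and $C$, extended by zero off the closure of the common form domain. Hence $L^{(1)}$ is this form sum.

Let $\psi\in H^{\rm fin}$ be a unit vector, and put $\xi=|\psi^*|$, computed in $H=L^2(M)$. The vectors $\xi$ and $\psi$ induce the same state on $M$, and $J\xi=\xi$. So $C[\xi]=2Y[\psi]$.

Apply (3.1) to $\Theta=e^{-sB}$ and $\zeta=\psi$. Subtract both sides from $2$, divide by $s$, and let $s\downarrow0$. By monotone convergence,
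$$B[\xi]+B[\,|\psi|\,]\le2B[\psi].$$
Since $B[\,|\psi|\,]\ge m(F)$, it follows that
$$h_*\le B[\xi]+C[\xi]\le2\langle T(F+f)\psi,\psi\rangle-m(F).$$
Taking the infimum over $\psi$ gives $h_*\le2m(F+f)-m(F)$.

Both $F$ and $F+f$ are supported in $X$, so (2.1) applies to them. The function $F+f$ equals $1$ on $S$ and equals $F$ on $S'$, and $F$ is $r$-invariant. Hence the derivative terms cancel in $2m(F+f)-m(F)$. What remains is
$$\frac c{48\pi}\int(F+2f)\,d\theta=\frac c{48\pi}\cdot2\pi=\frac c{24}.$$
The bound $h_*\ge0$ is part of (N4). ∎

## 6. A ground state forces finite index

**Theorem 6.1.** *If $h_*$ is an eigenvalue of $L^{(1)}$, then $\mu_{\mathcal A}<\infty$.*

*Proof.* **Step 1: a ground state for one circle gives an invariant vector for the other.** Let $\{k,l\}=\{1,3\}$. Suppose that the bottom of the spectrum of $L^{(k)}$ is an eigenvalue, with eigenprojection $e_k$.

Every element of $M$ commutes with $\pi_k(\mathcal A(S'))$, by (4.2). If it also commutes with $e^{-L^{(k)}}$, then it commutes with all rotated copies of this algebra, and hence with $\pi_k(\mathcal A)$ by additivity. Conversely, $e^{-L^{(k)}}\in\pi_k(\mathcal A)''$. Proposition 4.1 therefore gives
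$$M\cap\{e^{-L^{(k)}}\}'=\mathcal A(I_l),$$
which is a factor. By Propositions 5.2 and 3.1, there is a faithful normal conditional expectation
$$\mathcal E_k:M\to\mathcal A(I_l),\qquad e_kxe_k=\mathcal E_k(x)e_k, \tag{6.1}$$
and $\mathcal A(I_l)$ acts standardly on $e_kH$ with conjugation $J$.

By uniqueness of the standard form, there is a unitary $V:H\to e_kH$ such that
$$Vx=\beta_l(x)V\quad(x\in\mathcal A(S)),\qquad VJ_0=JV.$$
It follows that $Vx=\beta_l^\sharp(x)V$ for $x\in\mathcal A(S')$. Thus $V$ intertwines the vacuum representation with $\pi_l$ on both half circles.

The projection $e_k\in\pi_k(\mathcal A)''$ commutes with $U_l$. So $V^*U_l(\delta_t)V$ is a unitary implementing $\alpha_{\delta_t}$ on $\mathcal A(S)$ and on $\mathcal A(S')$. These two algebras generate $B(H)$, so this unitary is a scalar multiple of $U(\delta_t)$. Therefore $V\Omega$ is an eigenvector of the group $U_l(\delta_t)$.

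By (N6), $V\Omega\in e_kH$ is Möbius invariant for $U_l$. It is separating for $\mathcal A(I_l)$, because $\Omega$ is separating for $\mathcal A(S)$. Since $L^{(l)}\ge0$, the bottom of the spectrum of $L^{(l)}$ is the eigenvalue $0$.

**Step 2: an expectation onto $N$.** By hypothesis, Step 1 applies with $k=1$. Its conclusion shows that it also applies with $k=3$. This second application gives a unit vector $\eta\in e_3H$ that is Möbius invariant for $U_1$ and separating for $\mathcal A(I_1)$. In particular $h_*=0$, and $\eta\in\ker L^{(1)}=e_1H$.

By (6.1), the state $\omega=\langle\,\cdot\,\eta,\eta\rangle$ on $M$ satisfies
$$\omega=\omega\circ\mathcal E_1=\omega\circ\mathcal E_3 .$$
It is faithful, because $\mathcal E_3$ and $\omega|_{\mathcal A(I_1)}$ are faithful. By Takesaki's theorem, its modular group preserves $\mathcal A(I_3)$ and $\mathcal A(I_1)$, and hence preserves $N$. So there is a unique $\omega$-preserving faithful normal conditional expectation $\mathcal E:M\to N$.

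**Step 3: ergodicity on the relative commutant.** Put $Z=N'\cap M$ and $\tau_t=\operatorname{Ad}U_1(\delta_t)$. By Lemma 4.2, $\tau_t$ preserves $M$, $N$ and $Z$. It also preserves $\omega$, and so it commutes with $\mathcal E$.

Let $z\in Z$ be fixed by all $\tau_t$. Then $z\eta$ is fixed by all $U_1(\delta_t)$, so it lies in $e_1H$ by (N6). Hence
$$z\eta=e_1ze_1\eta=\mathcal E_1(z)\eta .$$
Since $\eta$ is separating for $M$, we get $z=\mathcal E_1(z)\in\mathcal A(I_3)\cap N'=\mathbb C$. So $\tau$ acts ergodically on $Z$.

**Step 4: finiteness of the index.** A diffeomorphism that cyclically permutes $I_1,\dots,I_4$ carries the inclusion $N\subset M$ onto $M'\subset N'$. So there is also a faithful normal conditional expectation from $N'$ onto $M'$.

By (N7), $\mathcal E^{-1}$ restricts to a faithful normal semifinite weight $\chi$ on $Z$. It is scalar-valued because $M'$ is a factor. By naturality of $\mathcal E\mapsto\mathcal E^{-1}$, the weight $\chi$ is $\tau$-invariant.

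The Connes cocycle $(D\chi:D\omega|_Z)_s$ is therefore fixed by $\tau$. By Step 3 it is scalar, so it equals $\lambda^{is}$ for some $\lambda\in(0,\infty)$. This means that $\chi=\lambda\,\omega|_Z$. Consequently
$$\mu_{\mathcal A}\le\operatorname{Ind}\mathcal E=\chi(1)=\lambda<\infty .\qquad∎$$

**Proof of Theorem A.** The two alternatives exclude each other by (K1).

Suppose that $\mathcal A$ is not completely rational. By [MTW] and [LX, Theorem 5.3], $\mu_{\mathcal A}=\infty$. So $h_*$ is not an eigenvalue of $L^{(1)}$, by Theorem 6.1.

Disintegrate $\pi_1=\int^\oplus\rho_x$ into irreducible representations, as in (N5). The spectral projection of $L^{(1)}$ for $(-\infty,h_*]$ vanishes, so $h(\rho_x)>h_*$ for almost every $x$. For each $\epsilon>0$, the spectral projection for $(h_*,h_*+\epsilon)$ is non-zero, so $h(\rho_x)<h_*+\epsilon$ on a set of positive measure.

Hence there are irreducible representations whose weights decrease strictly to $h_*$. By Proposition 5.2, $h_*\le c/24$. ∎

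**Proof of Corollary B.** The implication 1⇒2 is part of (K1), and 2⇒3⇒4 are immediate. Condition 4 excludes the second alternative of Theorem A, so 4⇒1. ∎

## 7. Charge transporters and the braiding

In this section $\mathcal A$ is an arbitrary conformal net, and $\varpi=\pi_1$.

Let $E$ be a two-interval set, and let $G_1,G_2$ be the components of $E'$. Then
$$\hat{\mathcal A}(E)=\mathcal A(G_1')\cap\mathcal A(G_2').$$
So a representation $\pi$ acts on $\hat{\mathcal A}(E)$ in two ways, through $\pi_{G_1'}$ and through $\pi_{G_2'}$. The two actions agree on $\mathcal A(E)$. For $\varpi$ they agree nowhere else.

**Proposition 7.1.** *If $x\in\hat{\mathcal A}(E)$ and $\varpi_{G_1'}(x)=\varpi_{G_2'}(x)$, then $x\in\mathcal A(E)$.*

*Proof.* By diffeomorphism covariance of $\varpi$, it suffices to treat one set $E$. Take $E=K_2\cup K_4$, where $K_j\subset I_j\cap X$ is a small interval sharing an endpoint with $S$. Label the components of $E'$ so that $G_1=S$.

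Then $G_2'\subset X$, so $\varpi_{G_2'}(x)=x$. On the other hand, $\varpi_{G_1'}(x)\in M'$ by (4.2). Hence
$$x\in M'=\mathcal A(I_2)\vee\mathcal A(I_4).$$

Use (N2) to regard $x$ as an element of $\mathcal A(\tilde I_2)\bar\otimes\mathcal A(\tilde I_4)$. Let $\varphi$ be a normal functional on the second factor. The slice $(\mathrm{id}\otimes\varphi)(x)$ lies in $\mathcal A(I_2)$, so it commutes with $\mathcal A(I_2')$. It also commutes with $\mathcal A(G_2\cap\tilde I_2)$, because $x$ does.

The intervals $I_2'$ and $G_2\cap\tilde I_2$ cover $K_2'$. By additivity and Haag duality, the slice lies in $\mathcal A(K_2)$. In the same way, all slices on the other side lie in $\mathcal A(K_4)$. The commutation theorem for tensor products gives $x\in\mathcal A(K_2)\bar\otimes\mathcal A(K_4)=\mathcal A(E)$. ∎

The hypothesis of Proposition 7.1 is unchanged if $\varpi$ is replaced by a unitarily equivalent representation.

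Recall that a representation $\rho$ on $H$ is *localized in $K$* if $\rho_{K'}=\mathrm{id}$. Every non-zero representation is equivalent to one localized in any given interval $K$. By Haag duality, $\rho_I$ is then an endomorphism of $\mathcal A(I)$ for every interval $I\supset K$.

**Proof of Theorem C.** Let $E=K_1\cup K_2$ be an arbitrary two-interval set.

*Part 1.* Let $\sigma$ and $\tilde\sigma=\operatorname{Ad}u\circ\sigma$ be copies of $\varpi$ localized in $K_1$ and $K_2$ respectively. Both act trivially on the components of $E'$, so $u\in\hat{\mathcal A}(E)$.

Let $x$ commute with $\mathcal A(E)$ and with $u$. Then $x\in\hat{\mathcal A}(E')=\mathcal A(K_1')\cap\mathcal A(K_2')$, and
$$\sigma_{K_2'}(x)=u^*\tilde\sigma_{K_2'}(x)u=u^*xu=x=\sigma_{K_1'}(x).$$
Proposition 7.1, applied to $E'$, gives $x\in\mathcal A(E')$. Taking commutants shows that $\mathcal A(E)$ and $u$ generate $\hat{\mathcal A}(E)$.

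*Part 2.* Let $\rho$ have trivial monodromy with $\varpi$. Localize $\rho$ in $K_1$, and let $\tilde\rho=\operatorname{Ad}u\circ\rho$ be localized in $K_2$. Let $\sigma\cong\varpi$ be localized in $G_1$, and place the point at infinity in $G_2$. Then $\rho$ and $\tilde\rho$ are localized on opposite sides of $\sigma$.

By the definition of the statistics operators [FRS], the braiding and the opposite braiding of $\rho$ with $\sigma$ are, in some order, $1$ and $\sigma_{G_2'}(u^*)u$. Trivial monodromy means that they coincide. Hence
$$\sigma_{G_2'}(u)=u=\sigma_{G_1'}(u),$$
and $u\in\mathcal A(E)$ by Proposition 7.1.

Choose an interval $\tilde K_1\supset\overline{K_1}$ whose closure is disjoint from $\overline{K_2}$. In $\mathcal A(\tilde K_1)\bar\otimes\mathcal A(K_2)$ we have
$$u\,(\rho(x)\otimes1)=(x\otimes1)\,u,\qquad x\in\mathcal A(\tilde K_1).$$
So every slice $v=(\mathrm{id}\otimes\varphi)(u)\in\mathcal A(K_1)$ satisfies $v\rho(x)=xv$ for $x\in\mathcal A(\tilde K_1)$. The same relation holds for $x\in\mathcal A(K_1')$, by locality. These two intervals cover the circle, so by additivity $v$ intertwines $\rho$ with the vacuum representation.

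The projection $p$ onto the common kernel of all these slices lies in $\mathcal A(K_1)$. Every slice of $u(p\otimes1)$ vanishes, so $u(p\otimes1)=0$, and $p=0$. Thus the ranges of the operators $v^*$ span a dense subspace.

The vacuum representation is irreducible, so each non-zero $v^*$ is a multiple of an isometric embedding of it into $\rho$. Hence $\rho$ is a direct sum of copies of the vacuum representation. ∎
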